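# Finite time explosion for the 3D stochastic Yang–Mills equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stochastic Yang–Mills equation with DeTurck term
$$\partial_tA=-d_A^*F_A-d_Ad^*A+\xi$$
on the three-dimensional torus, driven by space-time white noise, is not globally well-posed for any compact non-abelian structure group. From every smooth initial condition, zero included, the solution explodes with positive probability before any given time. Moreover, the gauge orbit of every smooth connection contains initial conditions for which this probability is arbitrarily close to one. The explosion has a topological cause and takes place along the gauge orbit. The proof combines a solution-dependent choice of scale and paracontrolled calculus with a quantitative stratification argument for the harmonic map heat flow. Its geometric input is that the inverse stereographic projection has smaller entropy than every non-constant harmonic cone.

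**Contents.** 1 Introduction · 2 Main results · 3 First steps · 4 A one-step comparison estimate · 5 Exploding solutions · 6 Approximate shrinkers · A Function spaces and paraproducts

## 1 Introduction

This article concerns the life span of solutions to the stochastic Yang–Mills (SYM) equation
$$\partial_tA_i=\Delta A_i+\big[A_j,\,2\partial_jA_i-\partial_iA_j+[A_j,A_i]\big]+\xi_i,\qquad A(0)=a,\tag{1.1}$$
for $(t,x)\in[0,\infty)\times\mathbf T^3$. The components $A_1,A_2,A_3$ take values in the Lie algebra $\mathfrak g$ of a compact group $G$, and $\xi$ is a space-time white noise. We have omitted the renormalisation. Equation (1.1) is the Langevin dynamic of the Yang–Mills measure, made parabolic by the DeTurck–Zwanziger term $-d_Ad^*A$. Chandra, Chevyrev, Hairer and Shen [CCHS22, CCHS24] constructed its solution in dimensions two and three, up to a possible explosion time $T^*$. We show that in dimension three explosion does occur: if $\mathfrak g$ is not abelian, then $\mathbb P(T^*\le t)>0$ for every $t>0$ and every smooth initial condition.

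Three strands of the global theory of singular SPDEs are relevant here. The first exploits a damping nonlinearity, as for the $\Phi^4_3$ model [MW17]. Equation (1.1) has no such damping.

The second relies on an energy estimate. Hairer and Rosati [HR24] obtained in this way global solutions to the 2D Navier–Stokes equations with space-time white noise. Hairer and Zhao [HZ24] then proved bounds uniform in time when the noise is weak at high frequencies. Both works are motivated by (1.1). Its global well-posedness is raised as an open problem in [HR24], with the heuristic that its nonlinearity should behave like that of Navier–Stokes. In [HZ24] a uniform bound on its solution is named as a route to the three-dimensional Yang–Mills measure. Our result shows that in dimension three no such bound holds for the connection $A$ itself.

The third concerns two-dimensional gauge theories. Chevyrev and Shen [CS23] proved that the Yang–Mills measure is invariant for the dynamic on gauge orbits. Bringmann and Cao [BC24] obtained global solutions and gauge invariant bounds for the abelian Higgs model. Recently Bringmann, Cao, Hairer and Zhao [BCHZ26] constructed the non-abelian Yang–Mills–Higgs measure by stochastic quantisation. The explosion we find is a failure of the gauge fixing, so it does not obstruct results on gauge orbits in dimension three. It does show that restarting the solution in a new gauge, as is done in [CCHS24] to build a Markov process, cannot be avoided.

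We now describe the argument. If $A$ solves (1.1) and the $G$-valued map $g$ solves
$$g^{-1}\partial_tg=\partial_j(g^{-1}\partial_jg)+[A_j,g^{-1}\partial_jg],\tag{1.2}$$
then $A^g=gAg^{-1}-(dg)g^{-1}$ again solves (1.1), with a rotated noise. For $A=0$, equation (1.2) is the harmonic map heat flow into $G$. There are homotopically non-trivial maps $\mathbf T^3\to G$ concentrated in arbitrarily small balls. Chen and Ding [CD90], building on Struwe's monotonicity formula [Str88], showed that the flow of such maps blows up.

Their argument does not survive the noise as it stands. While $\|\nabla g\|_\infty\simeq\lambda$, the distribution $A$ causes an error of at most $\lambda^{-1/8}$, in a critical norm, in each time step of length $\lambda^{-2}$. If the solution lingers at a fine scale, for instance near a harmonic map, these errors may add up and destroy the monotonicity formula. The stability theorem for self-similar blow-up in [BDS17] does not help either, since it requires a symmetry that the noise breaks.

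We rule out lingering by starting below the entropy of all static singularities. In our normalisation, harmonic cones and lines of bubbles have entropy at least $1$. The inverse stereographic projection $\mathbf R^3\to S^3\subset G$ is topologically non-trivial and has entropy about $0.96$. Below the threshold $1$, we bound the number of steps spent at scale $\lambda$ by a power of a logarithm. For an initial map concentrated at scale $r$, the total error is then of order
$$\sum_{\lambda\gtrsim 1/r,\ \lambda\text{ dyadic}}\log^C(2+\lambda r)\,\lambda^{-1/8}\lesssim r^{1/8},$$
and the topological obstruction persists.

Several of our tools are borrowed. Measuring the noise at a scale that depends on the solution, and updating that scale at discrete times, follows [HR24]. The entropy is the analogue of that of Colding and Minicozzi [CM12]. The counting argument adapts the quantitative stratification of Cheeger, Haslhofer and Naber [CHN15], and the extraction of a bubble in Section 6 follows Lin [Lin99]. Steering a solution into an exploding region by a shift of the noise goes back to de Bouard and Debussche [dBD02]. The closest stochastic result known to us is that of Hocquet [Hoc19], who proved explosion for a harmonic map flow on the disc with a coloured noise that preserves corotational symmetry.

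### Notations

Functions on $\mathbf T^3=\mathbf R^3/\mathbf Z^3$ are identified with periodic functions on $\mathbf R^3$, and repeated indices are summed. We write $P_t=e^{t\Delta}$ and $(\mathcal If)_t=\int_0^tP_{t-t'}f_{t'}\,dt'$. The spaces $\mathcal C^\gamma_p$, $\mathcal C^\gamma=\mathcal C^\gamma_\infty$ and the products $\prec,\odot,\succ$ are recalled in Appendix A. The Hölder seminorm of order $\gamma$ is $[\cdot]_\gamma$. Throughout, $\kappa=1/100$ and $\alpha=1/2+\kappa$.

**Conventions.** The constants $c,C$ and those implicit in $\lesssim$ and $\simeq$ may change between occurrences. Unless stated otherwise they depend only on $G$.

## 2 Main results

We work in the following setting.

**Assumption 2.1.**

1. **(Group)** $G\subset U(N)$ is a compact Lie group whose Lie algebra $\mathfrak g$ is not abelian.
2. **(Noise)** The $\xi_i$ are independent $\mathfrak g$-valued space-time white noises with respect to an Ad-invariant scalar product.
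3. **(Renormalisation)** $\chi^\varepsilon$ is the parabolic rescaling of a smooth, compactly supported, non-anticipative mollifier that is radial in space. We denote by $A^\varepsilon$ the solution to (1.1) with $\xi_i$ replaced by $\chi^\varepsilon*\xi_i+C^\varepsilon A_i$, where $C^\varepsilon$ is the gauge covariant counterterm of [CCHS24].

The meaning of (1.1) is given by the next result.

**Theorem 2.2 (Chandra, Chevyrev, Hairer, Shen [CCHS24, Sections 2 and 5]).** *There is a metric space $\mathcal S$ of distributional connections which contains the smooth ones and embeds continuously into $\mathcal C^{-2/3}$. For some $\nu\in(1/2,1)$, the map $(g,a)\mapsto a^g$ extends to a continuous action of $\mathcal C^\nu(\mathbf T^3;G)$ on $\mathcal S$. For smooth $a$, the processes $A^\varepsilon$ converge in probability, locally uniformly on $[0,T^*)$, to a continuous $\mathcal S$-valued process $A$. Here $T^*>0$, and if $T^*<\infty$ then $A$ is unbounded in $\mathcal S$ as $t\uparrow T^*$.*

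Let $\mathbb P_a$ be the law of the solution started from $a$. We consider the event of explosion in every subcritical Hölder–Besov norm,
$$\mathcal E_t=\Big\{T^*\le t\ \text{ and }\ \limsup_{t'\uparrow T^*}\|A_{t'}\|_{\mathcal C^{-\gamma}}=\infty\ \text{ for all }\gamma<1\Big\}.$$

**Theorem 2.3 (Explosion).** *For every smooth connection $a$ and every $t>0$ we have $\mathbb P_a(\mathcal E_t)>0$.*

For suitable representatives of a gauge orbit, explosion is the typical behaviour.

**Theorem 2.4 (Explosion with high probability).** *There are a constant $C_*$ and smooth maps $g^{(r)}\colon\mathbf T^3\to G$, defined for small $r>0$, such that for every $K>0$*
$$\lim_{r\to0}\ \inf\Big\{\mathbb P_{a^{g^{(r)}}}(\mathcal E_{C_*r^2})\ :\ a\text{ smooth},\ \|a\|_\infty\le K\Big\}=1 .$$

Both theorems are proven at the end of Section 5.

**Remark 2.5.** For $a=0$ the initial conditions in Theorem 2.4 are flat. Hence no bound on the Yang–Mills action of the initial condition, however small, controls the life span. Since $\mathbb P_0(T^*\le C_*r^2)\to0$, the law of $T^*$ is not a function of the initial gauge orbit.

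**Remark 2.6.** The results we use from [CCHS24] are proven there in the presence of a Higgs field, and that field does not enter (1.2). Our proofs therefore apply unchanged to the Yang–Mills–Higgs system with smooth initial data.

**Remark 2.7.** We do not prove that explosion is almost sure, and we do not treat distributional initial conditions. The exploding solutions we construct are gauge equivalent, up to time $T^*$, to solutions that live longer.

## 3 First steps

Equation (1.2) does not depend on a scalar product on $\mathfrak g$, so we may choose a convenient one. We equip matrices with the multiple of $\operatorname{Re}\operatorname{tr}XY^*$ for which
$$\max\{|[X,Y]|: X,Y\in\mathfrak g\text{ orthonormal}\}=2.\tag{3.1}$$
The sectional curvatures $\frac14|[X,Y]|^2$ of $G$ are then at most $1$. The tension field of a $G$-valued map $v$ is
$$\tau(v)=\Delta v+N(v),\qquad N(v)=-\partial_jv\,v^*\partial_jv,$$
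and (1.2) reads
$$\partial_tg=\tau(g)+gA_jg^*\partial_jg-\partial_jg\,A_j.\tag{3.2}$$
We call $A$ the drift. For smooth drift and initial condition, (3.2) has a smooth $G$-valued solution for as long as $\nabla g$ remains bounded.

### 3.1 Recap: gauge covariance and local bounds

**Theorem 3.1 ([CCHS24, Section 6]).** *Let $a$ and $g_0$ be smooth. Let $g^\varepsilon$ solve (3.2) with drift $A^\varepsilon$ and initial condition $g_0$, and set $B^\varepsilon=(A^\varepsilon)^{g^\varepsilon}$. Then $(B^\varepsilon,g^\varepsilon)$ converges in probability to a continuous $\mathcal S\times\mathcal C^\nu$-valued process $(B,g)$, locally uniformly on $[0,T_*)$, where $T_*$ is the explosion time of the pair. Moreover, $B$ can be coupled with a process of law $\mathbb P_{a^{g_0}}$ so that the two agree on $[0,T_*)$.*

We also need the bound behind Theorem 2.2, allowing for a deterministic forcing $\zeta\in C_c^\infty((0,1)\times\mathbf T^3;\mathfrak g^3)$. Set
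$$Z_t=P_ta+(\mathcal I\zeta)_t,\qquad \|Z\|_*=\max_{|k|\le2}\ \sup_{0<t\le1}t^{(|k|+\kappa)/2}\|\partial^kZ_t\|_\infty,$$
where $k$ is a space-time multi-index and $|k|$ is its parabolic degree. Let $\mathbb Q$ be the measure under which $\xi-\zeta$ is a white noise. By the Cameron–Martin theorem it is equivalent to $\mathbb P$. Finally, let $\Psi^\varepsilon=\mathcal I(\chi^\varepsilon*(\xi-\zeta))$.

**Lemma 3.2.** *For all $K,\delta>0$ there exist $R>0$ and $T\in(0,1]$ such that the following holds whenever $a$ is smooth and $\|Z\|_*\le K$. We have $\mathbb Q(T^*>T)\ge1-\delta$. For every sufficiently small $\varepsilon$, with $\mathbb Q$-probability at least $1-\delta$, the solution $A^\varepsilon$ exists on $[0,T]$ and*
$$\sup_{0<t\le T}t^{1/5}\|A^\varepsilon_t-\Psi^\varepsilon_t\|_{\mathcal C^{-1/8}}\le R.$$

*Proof.* This is a consequence of the fixed point argument in [CCHS24, Section 5]. There the solution is written as $\Psi^\varepsilon+P_ta+\hat A^\varepsilon$. The remainder $\hat A^\varepsilon$ is the reconstruction of a fixed point in a space of modelled distributions of order slightly above $3/2$. Its lowest homogeneity, and for our data also its blow-up exponent at $t=0$, can be taken arbitrarily close to zero.

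The initial condition enters only through the function $P_ta$. A smooth forcing replaces this function by $P_ta+\mathcal I(\chi^\varepsilon*\zeta)$, which converges smoothly to $Z$. It changes neither the model nor the counterterm.

The bound $\|Z\|_*\le K$ controls the Taylor lift of $Z$ as a singular modelled distribution with blow-up exponent $-\kappa$. The products $Z\partial Z$, $Z\partial\Psi$ and $\Psi\partial Z$ then have exponents larger than $-2$, so they are controlled by the multiplication and integration theorems of [Hai14, Sections 6 and 7]. Hence the existence time and the norm of the fixed point depend only on $K$ and on the norms of the stochastic objects built from $\xi-\zeta$. Under $\mathbb Q$ these norms are tight, and their laws do not depend on $a$ or $\zeta$. Since $\|Z_t\|_\infty\le Kt^{-\kappa/2}$, the claim follows. ∎

### 3.2 Intermezzo: the size of the drift

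With $A\in\mathcal C^{-\alpha}$ one expects $\nabla g\in\mathcal C^{1-\alpha}$, so the product in (3.2) just fails to be classical. We therefore measure a smooth drift $A=\Psi+Y$ by
$$\mathbf N_T(\Psi,Y)=\sup_{0<t\le T}\Big\{\|\Psi_t\|_{\mathcal C^{-\alpha}}+t^{1/5}\|(\nabla\mathcal I\Psi\odot\Psi)_t\|_{\mathcal C^{-1/8}}+t^{1/5}\|Y_t\|_{\mathcal C^{-1/8}}\Big\},$$
where all products of scalar components are included.

**Lemma 3.3.** *The $\mathbb Q$-expectation of $\mathbf N_1(\Psi^\varepsilon,0)$ is bounded uniformly in $\varepsilon$.*

*Proof.* The Fourier coefficients of $\Psi^\varepsilon_t$ and $\nabla\mathcal I\Psi^\varepsilon_t$ have variances $O(\langle k\rangle^{-2})$ and $O(\langle k\rangle^{-4})$. The mean of the resonant product is a sum over $k\in\mathbf Z^3$ of an odd function of $k$, so it vanishes. Its $j$-th Paley block has pointwise variance at most
$$C2^{3j}\sum_{|k|\gtrsim2^j}\langle k\rangle^{-6}\lesssim1,$$
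while that of $\Psi_t^\varepsilon$ has variance $O(2^j)$. For time increments the same bounds hold with an extra factor $(2^{2j}|t-t'|)^\theta$, for small $\theta>0$. Gaussian hypercontractivity, Besov embedding and Kolmogorov's criterion conclude the proof. ∎

The core of this work is the following deterministic statement, which is proven in Section 5.

**Proposition 3.4.** *There are $C_*$ and smooth maps $g^{(r)}$ with the following property. For every $R$ there is $r_R>0$ such that, if $r\le r_R$ and the smooth drift $A=\Psi+Y$ satisfies $\mathbf N_{C_*r^2}(\Psi,Y)\le R$, then the solution to (3.2) started from $g^{(r)}$ blows up before time $C_*r^2$. Moreover, for every $\Lambda\ge C_*/r$ there is a time $t_\Lambda$ preceding the blow-up with*
$$\sup_{t\le t_\Lambda}\|\nabla g_t\|_\infty\le C\Lambda,\qquad \|(A^g)_{t_\Lambda}\|_{\mathcal C^{-\gamma}}\ge c_\gamma\Lambda^{1-\gamma}\quad\forall\gamma\in(0,1).\tag{3.3}$$

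## 4 A one-step comparison estimate

On the time scale set by its gradient, $g$ is close to a harmonic map heat flow.

**Proposition 4.1.** *There are constants $\mathfrak t\in(0,1]$ and $C_1$, and for every $R$ a constant $\lambda_R$, such that the following holds. Let $\mathbf N_T(\Psi,Y)\le R$ with $T\le1$, let $\lambda\ge\lambda_R$ be a power of two, and let $0\le t_0<t_1=t_0+\mathfrak t\lambda^{-2}\le T$. Let $g_{t_0}$ be smooth, with $\|\nabla g_{t_0}\|_\infty\le\lambda$ and $\|\nabla g_{t_0}\|_{L^2}\le1$. Then the solution $g$ to (3.2) and the solution $u$ to $\partial_tu=\tau(u)$, both started from $g_{t_0}$, exist on $[t_0,t_1]$ and satisfy*
$$\sup_{t_0\le t\le t_1}\|\nabla g_t\|_\infty\le C_1\lambda,\qquad[\nabla g_{t_1}]_{1/4}\le C_1\lambda^{5/4},\tag{4.1}$$
$$\|\nabla(g-u)_{t_1}\|_{L^2}\le\lambda^{-1/8}\|\nabla g_{t_0}\|_{L^2},\qquad\|\nabla(g-u)_{t_1}\|_{L^3}\le\lambda^{-1/8}.\tag{4.2}$$
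*If in addition $\|\nabla g_{t_1}\|_\infty\ge\lambda/2$, then $\|(A^g)_{t_1}\|_{\mathcal C^{-\gamma}}\ge c_\gamma\lambda^{1-\gamma}$ for all $\gamma\in(0,1)$.*

*Proof.* Rescale time by $\lambda^2$ and space by $\lambda$. By Lemma 4.2 below, the rescaled drift has size $\beta\le C(R)\lambda^{-19/40}$, so Lemma 4.3 applies for large $\lambda$. Undoing the scaling gives (4.1), as well as
$$\|\nabla(g-u)_{t_1}\|_{L^2}\lesssim\beta\|\nabla g_{t_0}\|_{L^2},\qquad\|\nabla(g-u)_{t_1}\|_\infty\lesssim\beta\lambda .$$
By interpolation the $L^3$ norm is $O(\beta\lambda^{1/3})$. Since $\frac{19}{40}-\frac13>\frac18$, we obtain (4.2).

For the last claim we stay in rescaled variables. As $g$ is Lipschitz, $gAg^*$ is $O(\beta)$ in $\mathcal C^{-\alpha}$ at the final time. The term $(\nabla g)g^*$ is bounded in $\mathcal C^{1/4}$ and has modulus at least $1/2$ at some point. Hence the average of $A^g$ against a bump function of small fixed width around that point has modulus at least $1/4$. Scaling back gives the bound. ∎

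It remains to prove the two lemmas. For a field $\phi$ write $\phi^\lambda(t,x)=\lambda^{-1}\phi(t_0+\lambda^{-2}t,\lambda^{-1}x)$, which lives on the torus of side $\lambda$.

**Lemma 4.2.** *In the setting of Proposition 4.1, $\mathbf N_{\mathfrak t}(\Psi^\lambda,Y^\lambda)\lesssim(R+R^2)\lambda^{-19/40}$.*

*Proof.* For $\gamma>0$ we have $\|\phi(\cdot/\lambda)\|_{\mathcal C^{-\gamma}}\lesssim\lambda^\gamma\|\phi\|_{\mathcal C^{-\gamma}}$. This gives the factor $\lambda^{\alpha-1}$ for $\Psi^\lambda$, and $\lambda^{-1+1/8+2/5}=\lambda^{-19/40}$ for $Y^\lambda$.

Let $Q=\mathcal I\Psi$, so that $\|\nabla Q_t\|_{\mathcal C^{1-\alpha}}\lesssim R$. The product $\nabla\mathcal I\Psi^\lambda\odot\Psi^\lambda$ equals $(\nabla Q\odot\Psi)^\lambda$, which scales like $Y^\lambda$, up to two corrections.

First, the time integral now starts at $t_0$. This subtracts $\nabla P_{t-t_0}Q_{t_0}\odot\Psi_t$, whose $L^\infty$ norm is $O(R^2(t-t_0)^{-3\kappa/2})$.

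Second, the two resonant products differ in the blocks of frequency $O(\lambda)$. The original blocks contribute $O(R^2\lambda^{2\kappa})$ in $L^\infty$. So do the new ones, because for $t-t_0\le\lambda^{-2}$ the part of $\nabla(Q_t-P_{t-t_0}Q_{t_0})$ with frequency $O(\lambda)$ is $O(R\lambda^{\alpha-1})$.

After rescaling, both corrections are $O(R^2\lambda^{-1+3\kappa}t^{-3\kappa/2})$. ∎

**Lemma 4.3.** *There are $\mathfrak t,\beta_0>0$ such that the following holds on every torus of side at least $1$. Let $\beta=\mathbf N_{\mathfrak t}(\Psi,Y)\le\beta_0$, and let $g_0$ be smooth with $\|\nabla g_0\|_\infty\le1$. Then $g$ and $u$ exist on $[0,\mathfrak t]$, and for $t\le\mathfrak t$ and $p\in\{2,\infty\}$*
$$\|\nabla g_t\|_\infty+t^{1/8}\|\nabla g_t\|_{\mathcal C^{1/4}}\lesssim1,\qquad\|g_t-u_t\|_{W^{1,p}}\lesssim\beta\max\{\|\nabla g_0\|_{L^p},\mathbf 1_{p=\infty}\}.$$

*Proof.* Suppressing indices, the drift term in (3.2) is $fA$ with $f=\Gamma(g)\nabla g$, where $\Gamma$ is a polynomial in $g$ and $g^*$. Setting $H=f\succ\Psi+f\odot\Psi+fY$, we have
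$$g_t=P_tg_0+\mathcal I\big(N(g)+f\prec\Psi+H\big)_t.\tag{4.3}$$
On an interval $[0,T']$ on which $g$ is smooth, with $T'\le\mathfrak t$, define
$$[\![v]\!]_p=\sup_{0<t'<t\le T'}\Big\{\|v_t\|_{L^p}+t^{1/8}\|v_t\|_{\mathcal C_p^{1/4}}+\Big(\frac{t'}{t-t'}\Big)^{1/8}\|v_t-v_{t'}\|_{L^p}\Big\},$$
together with the finite quantities
$$X_2=[\![\nabla g]\!]_2,\qquad X_\infty=[\![g]\!]_\infty+[\![\nabla g]\!]_\infty,\qquad H_p=\sup_{t\le T'}t^{1/3}\|H_t\|_{\mathcal C_p^{1/4-\alpha}} .$$
Assume for now that $X_\infty\le M$, and allow implicit constants to depend on $M$. Then $[\![f]\!]_p+\sup_t\|N(g_t)\|_{L^p}\lesssim X_p$.

*Step 1: Paracontrolled structure.* Let $Q=\mathcal I\Psi$, which is $O(\beta)$ in $\mathcal C^{2-\alpha}$, and define $v^\sharp=\nabla g-f\prec\nabla Q$. We claim that
$$\|v^\sharp_t\|_{\mathcal C_p^{3/5}}\lesssim t^{-1/3}(X_p+H_p).\tag{4.4}$$
In this norm, $\nabla P_tg_0$ and $\nabla\mathcal IN(g)$ are $O(t^{-3/10}X_p)$, and $\nabla\mathcal IH$ is bounded by
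$$CH_p\int_0^t(t-t')^{-0.93}(t')^{-1/3}\,dt'.$$
Next, $\mathcal I(f\prec\Psi)_t-f_t\prec Q_t$ is the integral over $t'\in[0,t]$ of
$$\big(P_{t-t'}(f_{t'}\prec\Psi_{t'})-f_{t'}\prec P_{t-t'}\Psi_{t'}\big)+(f_{t'}-f_t)\prec P_{t-t'}\Psi_{t'}.$$
By Lemma A.1, both terms are $O(\beta X_p(t-t')^{-0.93}(t')^{-1/8})$ in $\mathcal C_p^{8/5}$. Finally, $\nabla f\prec Q$ is $O(\beta X_pt^{-1/8})$ in $\mathcal C_p^{3/5}$. This proves (4.4).

*Step 2: The resonant product.* With the commutator $\mathrm C$ of Lemma A.1 we have
$$\nabla g\odot\Psi=f\,(\nabla Q\odot\Psi)+\mathrm C(f,\nabla Q,\Psi)+v^\sharp\odot\Psi,$$
$$f\odot\Psi=\Gamma(g)(\nabla g\odot\Psi)+\mathrm C(\Gamma(g),\nabla g,\Psi)+\big(\Gamma(g)\succ\nabla g+\Gamma(g)\odot\nabla g\big)\odot\Psi .$$
For the first line we use $\frac14+(1-\alpha)-\alpha>0$, $\frac35>\alpha$ and $\frac18+\frac15<\frac13$. For the second we use that $\Gamma(g)$ is bounded in $\mathcal C^{3/4}$. Both lines are then $O(\beta t^{-1/3}(X_p+H_p))$ in $\mathcal C_p^{-1/8}$.

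The term $fY$ obeys the same bound, and $f\succ\Psi$ is $O(\beta t^{-1/8}X_p)$ in $\mathcal C_p^{1/4-\alpha}$. Thus $H_p\lesssim\beta(X_p+H_p)$. For small $\beta_0$ we conclude that $H_p\lesssim\beta X_p$.

*Step 3: Conclusion.* We have $\|f\prec\Psi\|_{\mathcal C_p^{-\alpha}}\lesssim\beta X_p$. The heat kernel bounds of Lemma A.1 now give
$$[\![\mathcal I(fA)]\!]_p+[\![\nabla\mathcal I(fA)]\!]_p\lesssim\beta X_p.\tag{4.5}$$
The tightest estimate is that of $\nabla\mathcal IH$ in $L^p$, which involves the bounded integral $\int_0^t(t-t')^{-0.63}(t')^{-1/3}dt'$. Hence (4.3) yields
$$X_p\le C_0\big(\|\nabla g_0\|_{L^p}+\mathbf 1_{p=\infty}\big)+C(M)(\mathfrak t^{1/2}+\beta)X_p,$$
with $C_0$ independent of $M$. Choose $M=5C_0$, and then $\mathfrak t$ and $\beta_0$ so that the last coefficient is at most $1/2$. By continuity in $T'$, the solution exists on $[0,\mathfrak t]$ and $X_p\le2C_0(\|\nabla g_0\|_{L^p}+\mathbf 1_{p=\infty})$.

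The same holds for $u$, which corresponds to $A=0$. The difference $w=g-u$ equals $\mathcal I(N(g)-N(u))+\mathcal I(fA)$, and $|N(g)-N(u)|\lesssim|w|+|\nabla w|$. After decreasing $\mathfrak t$, the bound on $w$ follows from (4.5). ∎

## 5 Exploding solutions

For a map $v\colon\mathbf R^3\to G$, a point $y\in\mathbf R^3$ and $s>0$, define
$$\Phi_{y,s}(v)=s\,P_s\big(|\nabla v|^2\big)(y),\qquad D_{y,s}(v)=s^2P_s\Big(\Big|\tau(v)-\frac{(\,\cdot-y)\cdot\nabla v}{2s}\Big|^2\Big)(y).$$
Both are invariant under parabolic scaling. The supremum of $\Phi_{y,s}(v)$ is the entropy of $v$. For a smooth periodic harmonic map heat flow $u$ and $t<\sigma$, Struwe's monotonicity formula [Str88] reads
$$\frac d{dt}\Phi_{y,\sigma-t}(u_t)=-\frac2{\sigma-t}D_{y,\sigma-t}(u_t).\tag{5.1}$$
By Hölder's inequality, for periodic maps and $s\le2$,
$$\big|\Phi_{y,s}(v)^{1/2}-\Phi_{y,s}(w)^{1/2}\big|\lesssim\|\nabla(v-w)\|_{L^3(\mathbf T^3)}.\tag{5.2}$$
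With the norm of $L^3(\mathbf R^3)$ on the right, this holds for all maps and all $s$.

We also use the winding number
$$W(v)=\int_{\mathbf T^3}\big\langle v^*\partial_1v,[v^*\partial_2v,v^*\partial_3v]\big\rangle\,dx .$$
It is the integral of the pull-back of a closed bi-invariant form, hence a homotopy invariant, and
$$|W(v)|\lesssim\|\nabla v\|_\infty\|\nabla v\|_{L^2}^2.\tag{5.3}$$

### 5.1 The entropy threshold

**Lemma 5.1.** *There are $\delta_0>0$ and smooth maps $g^{(r)}\colon\mathbf T^3\to G$, for small $r$, which equal the identity outside $B_r(0)$ and satisfy*
$$\|\nabla g^{(r)}\|_\infty\simeq r^{-1},\qquad|W(g^{(r)})|=4\pi^2,\qquad\sup_{y,\ s\le2}\Phi_{y,s}(g^{(r)})\le1-2\delta_0 .$$

*Proof.* Let $X,Y$ attain the maximum in (3.1). Then $Y$ is a top eigenvector of $-(\operatorname{ad}X)^2$, so $[X,[X,Y]]=-4Y$, and likewise $[Y,[Y,X]]=-4X$. Thus $X$, $Y$ and $\frac12[X,Y]$ are orthonormal and obey the commutation relations of the quaternions $i,j,k$. We obtain a homomorphism $\iota$ from the unit quaternions $S^3$ to $G$ which is an isometric immersion.

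Let $v\colon\mathbf R^3\to S^3$ be the inverse stereographic projection with $v(\infty)=1$. The function $|\nabla v|^2=12(1+|x|^2)^{-2}$ is radially decreasing, so $\Phi_{y,s}(v)\le\Phi_{0,s}(v)$. Put $q=1/(4s)$. Writing $(1+|x|^2)^{-2}=\int_0^\infty te^{-t(1+|x|^2)}dt$ and integrating by parts, we find
$$\Phi_{0,s}(v)=3q\int_0^\infty\frac{z\,e^{-qz}}{(1+z)^{3/2}}\,dz=3q\big((1+2q)I(q)-2\big),\qquad I(q)=\int_0^\infty\frac{e^{-qz}}{\sqrt{1+z}}\,dz .$$
This tends to zero as $s\to0$ and as $s\to\infty$, so its supremum is attained at a critical point. Since $I'=(1-\frac1{2q})I-\frac1q$, at a critical point we have
$$I(q)=\frac{6+4q}{4q^2+8q+1},\qquad\text{and therefore}\qquad\Phi_{0,s}(v)=\frac{12q}{4q^2+8q+1}\le1 .$$
Equality would require $q=1/2$ and $I(1/2)=4/3$. However,
$$I(1/2)=2\sqrt e\int_1^\infty e^{-z^2/2}dz=1.311\ldots$$
The entropy of $v$ is therefore strictly smaller than $1$.

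At infinity $|v-1|\lesssim|x|^{-1}$ and $|\nabla v|\lesssim|x|^{-2}$. Cutting off $\log v$ at a large radius changes $\nabla v$ by an arbitrarily small amount in $L^3$. By (5.2) we obtain a map $v_*$ of degree $\pm1$ and entropy smaller than $1$ which equals $1$ outside a ball. After a dilation, this is the unit ball.

Let $g^{(r)}$ be the periodic extension of $\iota\circ v_*(\cdot/r)$. For $s\le2$, the copies other than the one nearest to $y$ contribute $O(r)$ to $\Phi_{y,s}$. Finally, $|W(g^{(r)})|=2\operatorname{vol}(S^3)=4\pi^2$. ∎

The threshold $1$ matters because, below it, a non-trivial map cannot be almost self-similar about two different centres.

**Proposition 5.2.** *For all $\delta_0,\varepsilon_0>0$ there is $\delta>0$ with the following property. Let $v\colon\mathbf R^3\to G$ be smooth, with $\Phi_{x,s}(v)\le1-\delta_0$ for all $x$ and all $s\le4$. If $s,s'\in[1,4]$ and*
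$$\tfrac12\le|y-y'|+|s-s'|^{1/2}\le1,\qquad\Phi_{y,s}(v)\ge\varepsilon_0,$$
*then $D_{y,s}(v)+D_{y',s'}(v)\ge\delta$.*

We postpone the proof to Section 6.

### 5.2 Counting the steps

*Proof of Proposition 3.4.* No constant in this proof depends on $R$, $r$ or the drift, apart from the upper bound $r_R$ on $r$. Set $t_0=0$. Given $t_m$, let $\lambda_m$ be the smallest power of two with $\lambda_m\ge\|\nabla g_{t_m}\|_\infty$, and set
$$t_{m+1}=t_m+\mathfrak t\lambda_m^{-2}.$$
On $[t_m,t_{m+1})$ let $\tilde g$ be the harmonic map heat flow started from $g_{t_m}$.

Fix a small constant $J>0$. Our induction hypothesis is that Proposition 4.1 applies to the steps $m<n$, and that
$$t_n\le1,\qquad\sum_{m<n}\lambda_m^{-1/8}\le J .$$

*Step 1: Topology keeps the scale small.* The flow $\tilde g$ decreases the energy between its jumps. By (4.2),
$$\|\nabla g_{t_m}\|^2_{L^2}\le e^{2J}\|\nabla g^{(r)}\|_{L^2}^2\lesssim r,\qquad m\le n.$$
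Since $|W(g_{t_m})|=4\pi^2$, the bound (5.3) gives
$$\lambda_m\ge c/r,\qquad m\le n.\tag{5.4}$$

*Step 2: Almost monotonicity.* Let $y\in\mathbf R^3$ and $\sigma\le2$. The function $t\mapsto\Phi_{y,\sigma-t}(\tilde g_t)$ starts below $1-2\delta_0$ and obeys (5.1) between the times $t_m$. By (4.2) and (5.2), its square root jumps by at most $C\lambda_{m}^{-1/8}$ at $t_{m+1}$. Hence, for $t'\le t\le t_n$ with $t<\sigma$,
$$\Phi_{y,\sigma-t}(\tilde g_t)+2\int_{t'}^t\frac{D_{y,\sigma-t''}(\tilde g_{t''})}{\sigma-t''}\,dt''\le\Phi_{y,\sigma-t'}(\tilde g_{t'})+CJ.\tag{5.5}$$

Call $m\in\{1,\dots,n\}$ *marked* if $\lambda_m\ge\lambda_{m-1}$. For marked $m$, the second bound in (4.1) shows that $|\nabla g_{t_m}|\ge\lambda_m/4$ on a ball of radius $c/\lambda_m$ around some point $x_m$. Thus $\Phi_{x_m,\lambda_m^{-2}}(g_{t_m})\ge2\varepsilon_0$ for a constant $\varepsilon_0>0$.

We choose $J$ so that $CJ\le\delta_0\wedge\varepsilon_0$ in (5.5). With $\sigma_m=t_m+\lambda_m^{-2}$ we obtain
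$$\sup_{y,\ s\le1,\ t\le t_n}\Phi_{y,s}(\tilde g_t)\le1-\delta_0,\qquad\inf_{t\le t_m}\Phi_{x_m,\sigma_m-t}(\tilde g_t)\ge\varepsilon_0.\tag{5.6}$$
On the other hand, for $s\le2$,
$$\Phi_{y,s}(g^{(r)})\lesssim rs^{-1/2}e^{-d^2/8s},$$
where $d$ is the distance from $y$ to $B_r(0)+\mathbf Z^3$. Taking $t=0$ in (5.6), we may therefore assume that $|x_m|\lesssim r$, and we have $\sigma_m\lesssim r^2$.

*Step 3: Few steps at each scale.* Fix $\lambda$, and let $\mathcal M$ be the set of marked $m$ with $\lambda_m=\lambda$. We claim that
$$\#\mathcal M\lesssim\log^C(2+\lambda r).\tag{5.7}$$
We identify $m\in\mathcal M$ with the point $(x_m,\sigma_m)$ and use the distance $|x-x'|+|\sigma-\sigma'|^{1/2}$. Any set can be covered by boundedly many sets of half its diameter. Distinct elements of $\mathcal M$ satisfy $|\sigma_m-\sigma_{m'}|\ge\mathfrak t\lambda^{-2}$, so a set of diameter at most $\lambda^{-1}$ contains boundedly many of them.

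Since $t_1\simeq r^2$, we can fix a dyadic $\rho_0\simeq r$ with $4\rho_0^2\le t_1$. By Step 2 it suffices to count the elements of $\mathcal M$ in a set of diameter at most $\rho_0$.

For dyadic $\rho\in[\lambda^{-1},\rho_0]$ define
$$\mathcal D_m(\rho)=\int_{\sigma_m-4\rho^2}^{\sigma_m-\rho^2}\frac{D_{x_m,\sigma_m-t}(\tilde g_t)}{\sigma_m-t}\,dt .$$
These time intervals lie in $[0,t_m]$ and do not overlap, so $\sum_\rho\mathcal D_m(\rho)\le1$ by (5.5). Let $\delta$ be given by Proposition 5.2, and call $\rho$ *bad for $m$* if $\mathcal D_m(\rho)\ge\delta/8$. Each $m$ has at most $8/\delta$ bad scales.

Suppose that the distance between $m$ and $m'$ lies in $(\rho/2,\rho]$. For $t\in[\sigma_m-3\rho^2,\sigma_m-2\rho^2]$, both $\sigma_m-t$ and $\sigma_{m'}-t$ belong to $[\rho^2,4\rho^2]$. By (5.6), Proposition 5.2 applies to $\tilde g_t(\rho\,\cdot)$. Integrating over $t$ gives
$$\mathcal D_m(\rho)+\mathcal D_{m'}(\rho)\ge\delta/4,$$
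so $\rho$ is bad for $m$ or for $m'$.

Now group the points according to their set of bad scales. There are at most $(C\log(2+\lambda r))^{8/\delta}$ groups. Within a group, every distance exceeding $\lambda^{-1}$ lies in $(\rho/2,\rho]$ for one of the common bad scales $\rho$. Take the largest such $\rho$ and split the group into boundedly many pieces of diameter at most $\rho/2$. Each piece has diameter at most the next bad scale, or at most $\lambda^{-1}$ if none is left. Iterating, we see that a group has at most $C^{1+8/\delta}$ elements. This proves (5.7).

*Step 4: Conclusion.* Split $\{0,\dots,n\}$ into maximal runs on which $\lambda_m$ is strictly decreasing. For $q>0$, the sum of $\lambda_m^{-q}$ over a run is at most a constant times its last term. The last index $m$ of a run is either $n$ or is followed by a marked index, and $\lambda_{m+1}\le2C_1\lambda_m$ by (4.1). From (5.4) and (5.7) we get, for $q\in\{1/8,2\}$,
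$$\sum_{m\le n}\lambda_m^{-q}\lesssim r^q+\sum_{\lambda\ge c/r,\ \lambda\text{ dyadic}}\log^C(2+\lambda r)\,\lambda^{-q}\lesssim r^q .$$
In particular $t_{n+1}<C_*r^2/2$ for a suitable constant $C_*$, which we also take larger than $r\lambda_0$. If $r$ is small enough in terms of $R$, then $\lambda_n\ge\lambda_R$ and $\sum_{m\le n}\lambda_m^{-1/8}\le J$. Proposition 4.1 therefore applies to step $n$, and the induction continues.

It follows that $\sup_nt_n<C_*r^2$ and $\lambda_n\to\infty$, so $g$ blows up. Given $\Lambda\ge C_*/r$, let $t_\Lambda=t_m$ for the first $m$ with $\lambda_m\ge\Lambda$. This index is marked and $\lambda_{m-1}\simeq\Lambda$. Hence (3.3) follows from (4.1) and the last claim of Proposition 4.1. ∎

### 5.3 Back to the stochastic equation

We use the notation of Section 3.1.

**Lemma 5.3.** *For all $K,\delta>0$ there is $r_0>0$ such that the following holds for $r\le r_0$, whenever $a$ is smooth and $\|Z\|_*\le K$. Let $(B,g)$ be as in Theorem 3.1 with $g_0=g^{(r)}$. With $\mathbb Q$-probability at least $1-\delta$,*
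$$T_*\le C_*r^2\qquad\text{and}\qquad\limsup_{t\uparrow T_*}\|B_t\|_{\mathcal C^{-\gamma}}=\infty\quad\forall\gamma<1.\tag{5.8}$$

*Proof.* Convergence in probability is the same under $\mathbb P$ and $\mathbb Q$. Fix a sequence $\varepsilon_k\to0$ along which the convergences in Theorems 2.2 and 3.1 are almost sure. By Lemmas 3.2 and 3.3 there are $R$ and $T$, depending only on $K$ and $\delta$, such that the following event has $\mathbb Q$-probability at least $1-\delta$: we have $T^*>T$, and
$$\mathbf N_T(\Psi^{\varepsilon_k},A^{\varepsilon_k}-\Psi^{\varepsilon_k})\le R$$
for infinitely many $k$. We work on this event and keep only those $k$.

Choose $r_0\le r_R$ with $C_*r_0^2\le T$, and put $T_0=C_*r^2$. Proposition 3.4 applies to each $g^{\varepsilon_k}$ and provides times $t^k_\Lambda<T_0$.

Fix $\gamma\in[2/3,1)$, and suppose that $\|B_t\|_{\mathcal C^{-\gamma}}\le L$ on $\mathcal T=[0,T_0]\cap[0,T_*)$. Choose $\Lambda\ge C_*/r$ with $c_\gamma\Lambda^{1-\gamma}>L+1$. For every $t\in\mathcal T$, the uniform convergence of $B^{\varepsilon_k}$ on $[0,t]$ and the second bound in (3.3) force $t^k_\Lambda>t$ for large $k$. The first bound in (3.3) then gives $\|\nabla g_t\|_\infty\le C\Lambda$.

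Hence $\{g_t\}_{t\in\mathcal T}$ is precompact in $\mathcal C^\nu$. Since $A$ is continuous on $[0,T_0]$ and the gauge action is continuous, the family $B_t=(A^g)_t$, $t\in\mathcal T$, is precompact in $\mathcal S$. The pair therefore does not explode by time $T_0$, which means that $T_0\in\mathcal T$. But then $t^k_\Lambda>T_0$ for large $k$, a contradiction.

So $B$ is unbounded in $\mathcal C^{-\gamma}$ on $\mathcal T$. As $B$ is continuous on $[0,T_*)$, this proves (5.8) for $\gamma\ge2/3$, and hence for all $\gamma<1$. ∎

On the event (5.8), the process of law $\mathbb P_{a^{g^{(r)}}}$ provided by Theorem 3.1 agrees with $B$ up to $T_*$ and explodes at that time. Therefore
$$\mathbb P_{a^{g^{(r)}}}(\mathcal E_{C_*r^2})\ge\mathbb P\big((5.8)\text{ holds}\big).\tag{5.9}$$

*Proof of Theorem 2.4.* Take $\zeta=0$, so that $\mathbb Q=\mathbb P$ and $\|Z\|_*\lesssim\|a\|_\infty$. The result follows from Lemma 5.3 and (5.9). ∎

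*Proof of Theorem 2.3.* Let $r_0$ be given by Lemma 5.3 for $K=1$ and $\delta=1/2$. Fix $r\le r_0$ with $C_*r^2\le t$, and let $a'$ be the smooth connection with $(a')^{g^{(r)}}=a$.

Let $\vartheta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\eta>0$ set
$$\zeta_{t'}=\eta^{-1}\vartheta'(t'/\eta)P_{t'}a'.$$
For the initial condition $a'$ we then have $Z_{t'}=\vartheta(t'/\eta)P_{t'}a'$. Hence $\|Z\|_*\le C(a')\eta^{\kappa/2}$, which is at most $1$ for small $\eta$.

By Lemma 5.3, applied with initial condition $a'$, the event (5.8) has $\mathbb Q$-probability at least $1/2$. Since $\mathbb Q$ and $\mathbb P$ are equivalent, it has positive $\mathbb P$-probability. We conclude by (5.9). ∎

## 6 Approximate shrinkers

In this section we prove Proposition 5.2. We need three facts.

First, a non-constant harmonic map $w\colon S^2\to G$ is a conformal branched minimal immersion. By (3.1) and the Gauss equation, its induced curvature is at most $1$. The Gauss–Bonnet formula shows that its area is at least $4\pi$, that is,
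$$\int_{S^2}|\nabla w|^2\ge8\pi.\tag{6.1}$$
By the removable singularity theorem [SU81], the same bound holds for non-constant harmonic maps on $\mathbf R^2$.

Second, for smooth $v$ and a compactly supported vector field $U$, integration by parts gives
$$\int|\nabla v|^2\operatorname{div}U-2\langle\partial_iv,\partial_jv\rangle\partial_iU_j=2\int\langle\tau(v),U\cdot\nabla v\rangle.\tag{6.2}$$

The third fact is a standard $\varepsilon$-regularity estimate, whose short proof we include.

**Lemma 6.1.** *There is $\varepsilon_1>0$ such that, for smooth $G$-valued $v$ on a ball $B_\rho\subset\mathbf R^3$,*
$$\frac1\rho\int_{B_\rho}|\nabla v|^2+\rho\int_{B_\rho}|\tau(v)|^2\le2\varepsilon_1\qquad\Longrightarrow\qquad\rho\int_{B_{\rho/4}}|\nabla^2v|^2\lesssim1 .$$

*Proof.* By scaling we may take the unit ball. Radial fields in (6.2) show that $\theta(\rho)=\rho^{-1}\int_{B_\rho(y)}|\nabla v|^2$ satisfies
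$$\theta'\ge-2\rho^{-1/2}\|\tau(v)\|_{L^2}\,\theta^{1/2}.$$
Hence $\theta\lesssim\varepsilon_1$ for all balls $B=B_\rho(y)\subset B_{1/2}$.

Let $\varphi$ be a cut-off adapted to $B$, and let $\bar v$ be the mean of $v$ on $B$. By Poincaré's inequality, $w=\varphi(v-\bar v)$ has BMO norm $O(\varepsilon_1^{1/2})$. We use the inequality
$$\|\nabla w\|_{L^4}^2\lesssim\|w\|_{\mathrm{BMO}}\|\nabla^2w\|_{L^2}$$
from [Stz06], together with $|\Delta v|\le|\tau(v)|+C|\nabla v|^2$ and the interior $H^2$ estimate. They give
$$\rho^{1/2}\|\nabla^2v\|_{L^2(B_{\rho/4}(y))}\le C\varepsilon_1^{1/2}\rho^{1/2}\|\nabla^2v\|_{L^2(B_\rho(y))}+C.$$
For small $\varepsilon_1$ the claim follows from the absorption lemma [Sim96, Section 2.8]. ∎

*Proof of Proposition 5.2.* Suppose that the statement fails. Then there are maps $v_k$ and parameters satisfying the hypotheses for which both $D$-terms tend to zero. We may assume that $y=0$ and that the other parameters converge to $s,s',y'$. We pass to subsequences without further mention.

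The entropy bound gives
$$\int_{B_\rho(x)}|\nabla v_k|^2\lesssim\rho\qquad\text{for all }x\text{ and }\rho\le1.\tag{6.3}$$
Thus $|\nabla v_k|^2dx$ converges weakly to a measure $\mu$ without atoms, and $\tau(v_k)$ is bounded in $L^2_{\rm loc}$. Subtracting the two approximate equations, we find
$$V\cdot\nabla v_k\to0\ \text{ in }L^2_{\rm loc},\qquad V(x)=\frac xs-\frac{x-y'}{s'}=\omega x+e,$$
where $\omega\in\mathbf R$ and $e\in\mathbf R^3$ are not both zero.

*Step 1: Invariance of the limit measure.* Taking $U=\varphi V$ in (6.2) and passing to the limit gives
$$\int(V\cdot\nabla\varphi+\omega\varphi)\,d\mu=0$$
for all test functions $\varphi$. If $\omega=0$, then $\mu$ is invariant under translations along $e$. If $\omega\ne0$, then $\mu$ is homogeneous of degree one about the zero $x_0$ of $V$. In both cases the set
$$\Sigma=\Big\{x:\liminf_{\rho\to0}\rho^{-1}\mu(B_\rho(x))>\varepsilon_1\Big\}$$
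is invariant under the flow of $V$. By Lemma 6.1, the sequence $v_k$ is bounded in $H^2$ near every point outside $\Sigma$.

*Step 2: No concentration.* We claim that $V$ vanishes on $\Sigma$. Otherwise $\Sigma$ contains a straight segment along which $V$ is non-zero and tangent. In this step we use coordinates in which the segment lies on the $x_3$-axis, and we fix a ball $B$ containing it in its interior.

By the weak type bound for the one-dimensional maximal function, there are points $z_k=(0,0,c_k)$ on the segment such that
$$\sup_{\rho>0}\ \frac1\rho\int_{B\cap\{|x_3-c_k|<\rho\}}|V\cdot\nabla v_k|^2\to0.\tag{6.4}$$
We may assume that $z_k\to z\in\Sigma$. Let $\ell_k(x)$ be the smallest $\rho\le1$ with $\int_{B_\rho(x)}|\nabla v_k|^2=\varepsilon_1\rho$, and set $\ell_k(x)=1$ if there is none. Since $z\in\Sigma$, we have $\ell_k(z_k)\to0$. Put $L_k=\ell_k(z_k)^{-1/2}$.

Starting from $z_k$, we move within the plane $\{x_3=c_k\}$ as follows. If some point within distance $L_k\ell_k(x)$ of the current point $x$ has $\ell_k<\ell_k(x)/2$, we move there. The total distance travelled is at most $2/L_k$. The process stops, because $v_k$ is smooth and so $\ell_k$ is bounded below on compact sets. Call the final point $x_k$, and define
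$$w_k(x)=v_k\big(x_k+\ell_k(x_k)x\big).$$

Then $\int_{B_1}|\nabla w_k|^2=\varepsilon_1$ and $\tau(w_k)\to0$ in $L^2_{\rm loc}$. The maps $w_k$ inherit the entropy bound at scales tending to infinity. By (6.4), and since $V(z)$ is a non-zero multiple of $e_3$, we have $\partial_3w_k\to0$ in $L^2_{\rm loc}$.

By the choice of $x_k$ and Lemma 6.1, the sequence $w_k$ is locally bounded in $H^2$ on the slab $\{|x_3|<1/8\}$. There it converges strongly in $H^1_{\rm loc}$ to a harmonic map $w$ that does not depend on $x_3$. As in Step 1, the limit of $|\nabla w_k|^2dx$ is invariant under vertical translations, so it equals $|\nabla w|^2dx$ on all of $\mathbf R^3$. In particular $w$ is not constant. For every $s>0$ the entropy bound gives
$$\frac1{4\pi}\int_{\mathbf R^2}|\nabla w|^2e^{-|x|^2/4s}\,dx\le1 .$$
Thus $\int_{\mathbf R^2}|\nabla w|^2\le4\pi$, which contradicts (6.1).

*Step 3: Conclusion.* The set $\{V=0\}$ has at most one point. By Step 2 and (6.3), the maps $v_k$ converge strongly in $H^1_{\rm loc}(\mathbf R^3)$ to a map $v$ with $\Phi_{0,s}(v)\ge\varepsilon_0$. So $v$ is not constant. On $\{V\neq0\}$ it belongs to $H^2_{\rm loc}$ and satisfies
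$$V\cdot\nabla v=0,\qquad\tau(v)=\frac{x\cdot\nabla v}{2s}.$$
By elliptic regularity it is smooth there.

If $\omega\ne0$, then $v$ is homogeneous of degree zero about $x_0$. The tension $\tau(v)$ is homogeneous of degree $-2$, whereas $x\cdot\nabla v=x_0\cdot\nabla v$ is homogeneous of degree $-1$. Both must therefore vanish, and $v$ is the cone over a non-constant harmonic sphere. Since $P_1(|\cdot|^{-2})(0)=1/2$, the bound (6.1) yields
$$\Phi_{x_0,1}(v)\ge\frac{8\pi}{4\pi}\cdot\frac12=1.$$
This contradicts the entropy bound.

If $\omega=0$, then $v$ solves $\tau(v)=x\cdot\nabla v/(2s)$ on the plane orthogonal to $e$. We apply (6.2) in that plane with $U=xe^{-|x|^2/4s}$, which (6.3) allows. All terms cancel except one, leaving
$$\int_{\mathbf R^2}|x|^2|\nabla v|^2e^{-|x|^2/4s}\,dx=0 .$$
So $v$ is constant, which is again a contradiction. ∎

## A Function spaces and paraproducts

Let $(\Delta_j)_{j\ge-1}$ be the Paley blocks of a fixed radial dyadic partition of unity on $\mathbf R^3$, acting on periodic distributions. We set
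$$\|f\|_{\mathcal C_p^\gamma}=\sup_j2^{j\gamma}\|\Delta_jf\|_{L^p},\qquad f\prec h=h\succ f=\sum_{i<j-1}\Delta_if\,\Delta_jh,\qquad f\odot h=\sum_{|i-j|\le1}\Delta_if\,\Delta_jh .$$
For vector- or matrix-valued fields these products are taken between scalar components. The commutator used in Section 4 is
$$\mathrm C(f,h,k)=(f\prec h)\odot k-f\,(h\odot k).$$

In the next lemma we abbreviate Besov norms by their regularity index. The left-hand side and any one factor on the right have integrability $p\in[1,\infty]$, and the other factors have integrability $\infty$. The proofs use only convolution kernels on $\mathbf R^3$, so the constants do not depend on the period.

**Lemma A.1 ([BCD11, Chapter 2], [GIP15], [MW17, Appendix A]).** *For $t\in(0,1]$ the following estimates hold.*

1. *Paraproducts: $\|f\prec h\|_{\gamma_2}\lesssim\|f\|_{L^p}\|h\|_{\gamma_2}$. Moreover,*
$$\|f\prec h\|_{\gamma_1+\gamma_2}\lesssim\|f\|_{\gamma_1}\|h\|_{\gamma_2}\ \text{ if }\gamma_1<0,\qquad\|f\odot h\|_{\gamma_1+\gamma_2}\lesssim\|f\|_{\gamma_1}\|h\|_{\gamma_2}\ \text{ if }\gamma_1+\gamma_2>0.$$

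2. *If $\gamma_1\in(0,1)$ and $\gamma_2+\gamma_3<0<\gamma_1+\gamma_2+\gamma_3$, then*
$$\|\mathrm C(f,h,k)\|_{\gamma_1+\gamma_2+\gamma_3}\lesssim\|f\|_{\gamma_1}\|h\|_{\gamma_2}\|k\|_{\gamma_3}.$$

3. *If $\gamma_1\in(0,1)$ and $\gamma\ge\gamma_1+\gamma_2$, then*
$$\|P_t(f\prec h)-f\prec P_th\|_\gamma\lesssim t^{(\gamma_1+\gamma_2-\gamma)/2}\|f\|_{\gamma_1}\|h\|_{\gamma_2}.$$

4. *Heat kernel bounds: $\|P_tf\|_{\gamma'}\lesssim t^{(\gamma-\gamma')/2}\|f\|_\gamma$ for $\gamma'\ge\gamma$, and $\|(\mathcal If)_t\|_{\gamma+2}\lesssim\sup_{t'\le t}\|f_{t'}\|_\gamma$. Moreover,*
$$\|P_tf\|_{L^p}\lesssim t^{\gamma/2}\|f\|_\gamma\ \text{ if }\gamma<0,\qquad\|P_tf-f\|_{L^p}\lesssim t^{\gamma/2}\|f\|_\gamma\ \text{ if }\gamma\in(0,2).$$
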